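\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\kk}{\Bbbk}
\newcommand{\Oscr}{\mathcal O}
\newcommand{\Lscr}{\mathcal L}
\newcommand{\g}{\mathfrak g}
\newcommand{\tf}{\mathfrak t}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\uf}{\mathfrak u}
\newcommand{\slf}{\mathfrak{sl}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sha}{Sha}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
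\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newtheorem{iproposition}[itheorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\title[Isomorphisms of enveloping skew fields]{Symplectic divisors and the isomorphism problem for enveloping skew fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Enveloping skew field, Gelfand--Kirillov conjecture, Poisson field}
\subjclass{17B35, 16K40, 17B63, 14E08}

\begin{document}
\begin{abstract}
The Gelfand--Kirillov conjecture predicted that the enveloping skew field of a reductive Lie algebra remembers only the dimension and the rank. The conjecture holds in type $A$, and Premet disproved it in types $B$, $D$, $E$ and $F$. In this paper we determine exactly what the skew field remembers: the dimension, the rank, and the simple ideals which are not of type $A$. In particular, a simple Lie algebra is determined by its enveloping skew field.

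The proof rests on a property of those divisors at infinity of an adjoint orbit along which the symplectic form remains regular and non-degenerate.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Throughout, $k$ denotes an algebraically closed field of characteristic zero. For a finite dimensional Lie algebra $\g$ we write $D(\g)$ for the skew field of fractions of $U(\g)$. Gelfand and Kirillov \cite{GK1} began the classification of these skew fields. They conjectured that for algebraic $\g$ one always obtains a Weyl skew field $D_{n,s}=\Frac A_n(k[z_1,\dots,z_s])$, and they proved in particular that
\begin{equation}\label{typeA}
D(\slf_n)\cong D_{n(n-1)/2,\,n-1}.
\end{equation}
For semisimple $\g$ the conjecture becomes true after a finite extension of the center \cite{GK2}. The first counterexamples, which are not reductive, were found by Alev, Ooms and Van den Bergh \cite{AOV}. For simple Lie algebras Premet proved the following:

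\begin{iproposition}\cite{Premet}\label{A}
If $\g$ is simple and $D(\g)$ is a Weyl skew field, then $\g$ is of type $A_n$, $C_n$ or $G_2$.
\end{iproposition}

This reopens the question that the conjecture was meant to answer: \emph{when is $D(\g)\cong D(\g')$?} Our main result settles it for reductive Lie algebras. Let $\g^\natural$ be the sum of the simple ideals of $\g$ which are not of type $A$.

\begin{itheorem}(See Theorem \ref{main} below.)\label{B}
Let $\g$, $\g'$ be reductive Lie algebras over $k$. Then $D(\g)\cong D(\g')$ as $k$-algebras if and only if
\[
\dim\g=\dim\g',\qquad \rk\g=\rk\g',\qquad \g^\natural\cong\g'^\natural.
\]
\end{itheorem}

It follows that non-isomorphic simple Lie algebras have non-isomorphic skew fields. This applies for instance to $\mathfrak{so}_{13}$, $\mathfrak{sp}_{12}$ and $\mathfrak e_6$, which all have dimension $78$ and rank $6$. On the other hand $\slf_3^{\oplus3}$ and $\slf_4\oplus\slf_2^{\oplus 3}$ have the same skew field. If we allow Weyl generators and central variables to be adjoined, then $\g^\natural$ by itself is a complete invariant (Corollary \ref{stable}). Proposition \ref{A}, and its extension to types $C_n$ ($n\ge2$) and $G_2$, are contained in the special case $\g'^\natural=0$.

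\medskip

Premet's obstruction is the non-rationality of the generic adjoint orbit over the field of invariants. In types $C_n$ and $G_2$ this orbit is rational \cite{CTKPR,AFR}, so Theorem \ref{B} requires a finer invariant. We obtain one from the symplectic form.

Let $X$ be a form, over a field $F$, of a regular semisimple orbit. Its geometric Picard group is the weight lattice $P$, on which the Galois group acts through the Weyl group. Adding divisors at infinity to $X$ replaces $P$ by an extension of $P$ by a permutation lattice. We call a divisor \emph{symplectic} if the Kirillov--Kostant form is regular and non-degenerate at its generic point.

\begin{iproposition}(See Proposition \ref{lifting} below.)\label{C}
Assume $k\subset F$. If only symplectic divisors are added to $X$, then the resulting extension of Galois modules splits over the root lattice $Q\subset P$.
\end{iproposition}

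The inclusion $Q\subset P$ factors through a permutation lattice only in type $A$. This explains the role of type $A$ in Theorem \ref{B}, and it leads to the following commutative result:

\begin{itheorem}(See Theorem \ref{poisson} and Corollary \ref{poissoncor} below.)\label{D}
Let $\g$, $\g'$ be semisimple. If $\Frac S(\g)$ and $\Frac S(\g')$ are isomorphic as Poisson $k$-algebras, then $\g^\natural\cong\g'^\natural$.
\end{itheorem}

To return to skew fields we reduce modulo a prime $p$, where the center of $D(\g)$ becomes a Poisson field. Our proof of Proposition \ref{C} works in characteristic $p$ only when the orders of the poles involved are small compared to $p$. So we also need a bound for these orders which is independent of $p$ (Proposition \ref{bound}).

\medskip

Sections \ref{lattices} and \ref{divisors} contain the tools. A reader who is willing to accept Propositions \ref{compare} and \ref{lifting} may start at \S\ref{poissonsection}.

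\section{Acknowledgements}
Several ideas below come from earlier work. Studying $D(\g)$ through the center of its reduction modulo $p$ is Premet's strategy \cite{Premet}; see also Tikaradze \cite{Tik} for other skew fields. The Picard group modulo permutation lattices is a classical birational invariant, see \cite{CTS}. Colliot-Th\'el\`ene, Kunyavski\u\i, Popov and Reichstein \cite{CTKPR} applied it to generic orbits, and it is their obstruction which separates $B_n$ from $C_n$ in Lemma \ref{BC}. The Poisson bracket on the $p$-center was computed by Kac and Radul \cite{KR}. The use of such brackets together with degree bounds independent of $p$ goes back to work on Weyl algebras by Tsuchimoto \cite{Ts} and by Belov-Kanel and Kontsevich \cite{BK}.

\section{Lattices with a finite group action}\label{lattices}
In this section we show how to recover a root system from its root and weight lattices when permutation lattices are disregarded.

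\subsection{Permutation lattices}
Let $H$ be a finite group. A \emph{permutation lattice} is an $H$-lattice with an $H$-stable basis. For an $H$-lattice $M$ let $\Sha^i(H,M)\subset H^i(H,M)$ consist of the classes which vanish on every cyclic subgroup. The next lemma is standard.

\begin{lemma}\label{sha}
If $0\to\Pi\to M\to M''\to0$ is exact and $\Pi$ is a permutation lattice, then $\Sha^1(H,M)\cong\Sha^1(H,M'')$.
\end{lemma}
\begin{proof}
By Shapiro's lemma $H^1(-,\Pi)$ vanishes on all subgroups. Moreover $H^2(H,\Pi)$ is a sum of groups $\Hom(H_1,\QQ/\ZZ)$ with $H_1\subset H$, so $\Sha^2(H,\Pi)=0$. Hence a class in $\Sha^1(H,M'')$ lifts uniquely to $H^1(H,M)$. The lift vanishes on each cyclic subgroup $C$, since $H^1(C,M)\to H^1(C,M'')$ is injective.
\end{proof}

\subsection{Root and weight lattices}
For a reduced root system $\Phi$ we write $W$ for the Weyl group and $Q\subset P$ for the root and weight lattices. Their duals are $P^\vee=\Hom(Q,\ZZ)\supset Q^\vee=\Hom(P,\ZZ)$. We let $\Phi^\natural$ be the union of the irreducible components which are not of type $A$.

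\begin{lemma}\label{nofactor}
Let $\Phi$ be irreducible and not of type $A$, and let $\Gamma\to W$ be a surjection of finite groups. Then $Q\to P$ does not factor through a permutation $\Gamma$-lattice.
\end{lemma}
\begin{proof}
The Dynkin diagram has a subdiagram of type $B_2$, $D_4$ or $G_2$. The longest element $w$ of the corresponding subgroup of $W$ is an involution which acts as $-1$ on the roots of this subdiagram. Among these roots we can find $\alpha,\beta$ with $\langle\alpha,\beta^\vee\rangle=-1$.

Assume there is a factorization $Q\to\Pi\to P$. After taking invariants under $\ker(\Gamma\to W)$, we may assume that $\Pi$ is a permutation $W$-lattice. The image $a\in\Pi$ of $\alpha$ satisfies $wa=-a$, so $a=b-wb$ for some $b\in\Pi$. Thus $\alpha=\varpi-w\varpi$ with $\varpi\in P$. But then $\langle\alpha,\beta^\vee\rangle=2\langle\varpi,\beta^\vee\rangle$ is even.
\end{proof}

\begin{lemma}\label{BC}
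Let $H\to W$ be a homomorphism of finite groups.
\begin{enumerate}
\item In types $A_n$ and $C_n$ we have $\Sha^1(H,P)=0$.
\item In type $B_n$, $n\ge3$, there is a subgroup $H_0\subset W$ such that $\Sha^1(H,P)\neq0$ whenever $H$ has image $H_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
In type $A_n$ we have $P=\ZZ^{n+1}/\ZZ$. In type $C_n$, $P$ is the quotient of the lattice with basis $[\pm e_i]$ by the lattice with basis $[e_i]+[-e_i]$. So (1) follows from Lemma \ref{sha}.

In type $B_n$ we have $P=\ZZ^n+\ZZ(\frac12,\dots,\frac12)$. Put
\[
u_1=\tfrac12(e_1+e_2),\qquad u_2=\tfrac12(e_1-e_2),\qquad u_3=\tfrac12e_3.
\]
Let $H_0\cong(\ZZ/2)^2$ be the subgroup of $W$ which changes an even number of signs of $u_1,u_2,u_3$ and fixes $e_4,\dots,e_n$. By Lemma \ref{sha} we may divide by $\ZZ e_4+\dots+\ZZ e_n$ and assume $n=3$.

Then $P=\{\sum a_iu_i\mid a_i\in\ZZ,\ \sum a_i\text{ even}\}$. The map $(b_0,\dots,b_3)\mapsto\sum_{i=1}^3(b_0+b_i)u_i$ identifies the augmentation ideal of $\ZZ[H_0]$ with $P$. Therefore $H^1(H_0,P)=\ZZ/4$, and twice a generator vanishes on all cyclic subgroups. Since inflation is injective on $H^1$, this proves (2).
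\end{proof}

\begin{proposition}\label{compare}
Let $\Phi$, $\Phi'$ be root systems and let $\Gamma$ be a finite group with surjections onto $W$ and $W'$. Let $N$ be a $\Gamma$-lattice with surjections $N\to P$ and $N\to P'$ whose kernels are permutation lattices. Assume that $Q\to P$ and $Q'\to P'$ both lift equivariantly to $N$. Then $\Phi^\natural\cong\Phi'^\natural$.
\end{proposition}
\begin{proof}
Index the irreducible components by $i$ and $j$. The $\Gamma$-representations $V_i=P_i\otimes\QQ$ are irreducible and pairwise non-isomorphic, and so are the $V'_j$.

Let $\Phi_i\subset\Phi^\natural$. If the composition $Q_i\to N\to P'$ were zero, then $Q_i\to P_i$ would factor through $\ker(N\to P')$, contradicting Lemma \ref{nofactor}. Hence $V_i\cong V'_j$ for a unique $j$. The images of $\Gamma$ in $GL(V_i)$ and $GL(V'_j)$ are then the same reflection group, so $\Phi_i$ and $\Phi'_j$ have the same Coxeter diagram. By symmetry $i\mapsto j$ is a bijection between the components of $\Phi^\natural$ and those of $\Phi'^\natural$.

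Up to symmetry, it remains to exclude that $\Phi_i=B_n$ and $\Phi'_j=C_n$ with $n\ge3$. Let $H\subset\Gamma$ consist of the elements which map into $H_0\subset W_i$ and act trivially on the other components of $\Phi^\natural$. Then $H$ also acts trivially on the other components of $\Phi'^\natural$. Lemma \ref{BC} gives $\Sha^1(H,P)\ne0$ and $\Sha^1(H,P')=0$. However, by Lemma \ref{sha} both groups are isomorphic to $\Sha^1(H,N)$.
\end{proof}

\section{Symplectic divisors on adjoint orbits}\label{divisors}
\subsection{Regular fibers}\label{setting}
In this section $\kk$ is an algebraically closed field and $G/\kk$ is a simply connected semisimple group, with maximal torus $T$ and root system $\Phi$. The Lie algebras are $\tf\subset\g$. The characteristic is either zero or a prime $p$ which is large with respect to $\Phi$. In particular we may identify $\g$ with $\g^*$ using the Killing form $(-,-)$, and distinct roots have distinct differentials.

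Let $F\supset\kk$ be a field. A \emph{regular fiber} $X$ is the fiber of $\g\to\tf/W$ over a regular $F$-point $\chi$. It is a smooth affine variety, symplectic for the Kirillov--Kostant form $\omega$.

Let $L/F$ be a finite Galois extension, with group $\Gamma$, such that $\chi$ lifts to $\mu\in\tf(L)$. Then $X_L=G\mu\cong G/T$. The formula $\sigma(\mu)=\rho(\sigma)^{-1}\mu$ defines a homomorphism $\rho:\Gamma\to W$, through which $\Gamma$ acts on $P$, $Q$ and their duals. We say that $X$ has \emph{full monodromy} if $\rho$ is surjective. Choose representatives $n_\sigma\in G(\kk)$ for the $\rho(\sigma)$.

Put $K=L(X)$ and let $\xi\in\g(K)$ be the generic point of $X$. It is fixed by $\Gamma$. By Hilbert's Theorem 90 there is $g\in G(K)$ with $\xi=g\mu$, and then
\begin{equation}\label{cocycle}
\sigma(g)=g\,t_\sigma n_\sigma\qquad\text{with } t_\sigma\in T(K).
\end{equation}

A \emph{symplectic divisor} is the valuation $v:K^*\to\ZZ$ of a prime divisor on some smooth symplectic $L$-variety whose function field is $K$, with the same Poisson bracket. We say that $v$ has \emph{pole order at most $C$}, for an integer $C\ge0$, if all coordinates of $\xi$ have valuation $\ge-C$.

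Let $H\subset\Gamma$ be the stabilizer of $v$. By \eqref{cocycle} the elements $c_\sigma=v(t_\sigma)\in Q^\vee$, $\sigma\in H$, form a cocycle. Its class
\[
c(v)\in H^1(H,Q^\vee)
\]
does not depend on $g$. It may also be computed with a choice of $g$ over the completion of $K$.

\subsection{The main lemma}
\begin{lemma}\label{key}
Let $v$ be a symplectic divisor of pole order at most $C$. In characteristic $p$, assume that $p$ exceeds a constant depending only on $\Phi$, $|\Gamma|$ and $C$. Then $c(v)$ maps to zero in $H^1(H,P^\vee)$.
\end{lemma}
\begin{proof}
Let $\hat K$ be the completion of $K$, with valuation ring $\Oscr$ and residue field $\kappa$. Since $K=K^H\otimes_{L^H}L$ is unramified over $K^H$, there is an $H$-invariant uniformizer $\epsilon$.

\medskip\noindent\emph{Step 1: choice of a frame.}
Let $U$ be the unipotent subgroup given by the positive roots and let $\n$ be its Lie algebra. By the Iwasawa decomposition \cite[4.4.3]{BT} we may take $g=k_0u$ with $k_0\in G(\Oscr)$ and $u\in U(\hat K)$. Then $u\mu\in\mu+\epsilon^{-C}\n(\Oscr)$.

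The orbit map $U\to\mu+\n$ is a $T$-equivariant isomorphism defined over $L\subset\Oscr$. So $\epsilon^{C\delta}u\epsilon^{-C\delta}\in U(\Oscr)$, where $\delta$ is the sum of the positive coroots. After multiplying $g$ on the right by $\epsilon^{-C\delta}$ we have
\begin{equation}\label{bounded}
g\in G(\Oscr)\,\epsilon^{-C\delta}\,G(\Oscr).
\end{equation}

Put $m=|H|$, which we may assume is invertible in $\kk$, and put $x=\frac1m\sum_{\sigma\in H} c_\sigma$. Then
\begin{equation}\label{coboundary}
c_\sigma=x-\sigma x.
\end{equation}
Let $\tilde K=\hat K(\tau)$ with $\tau^m=\epsilon$, and let $R$ be its valuation ring. We let $H$ fix $\tau$. Let $\gamma$ be the $\hat K$-automorphism $\tau\mapsto\zeta\tau$, where $\zeta\in\kk$ is a primitive $m$-th root of unity. Put
\[
\epsilon^x=(mx)(\tau),\qquad s=(mx)(\zeta)\in T(\kk),\qquad \tilde g=g\,\epsilon^x.
\]
By \eqref{cocycle} and \eqref{coboundary} we have
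\[
\gamma(\tilde g)=\tilde g s,\qquad \sigma(\tilde g)=\tilde g\,t'_\sigma n_\sigma\quad\text{with }t'_\sigma=\epsilon^{-x}t_\sigma\epsilon^{\sigma x}\in T(R).
\]
Using the Cartan decomposition \cite[4.4.3]{BT}, write
\[
\tilde g=k_1\tau^yk_2,\qquad k_1,k_2\in G(R),\quad y\in Q^\vee.
\]
By \eqref{bounded} the poles of $\Ad(g)^{\pm1}$ are bounded in terms of $\Phi$ and $C$. Hence so are the $c_\sigma$ and $x$. It follows that the integers $\langle\alpha,y\rangle$, $\alpha\in\Phi$, are bounded in terms of $\Phi$, $C$ and $m$. Our hypothesis on $p$ thus allows us to assume
\begin{equation}\label{nonzero}
\langle\alpha,y\rangle\ne0\text{ in }\ZZ\quad\Longrightarrow\quad\langle\alpha,y\rangle\neq0\text{ in }\kk.
\end{equation}

\medskip\noindent\emph{Step 2: reduction to finding a parabolic subalgebra.}
Transport the Galois action on $\g(\tilde K)$ by $\Ad(\tilde g)$. This gives commuting actions
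\[
\sigma*a=\Ad(t'_\sigma n_\sigma)\sigma(a),\qquad\gamma*a=\Ad(s)\gamma(a).
\]
They preserve the lattices $\g(R)$ and $\Lscr=\Ad(\tilde g^{-1})\g(R)$. On $\g(\kappa)$ the element $\gamma$ acts as $s$, while $\sigma$ acts semilinearly and permutes the root spaces according to $\rho(\sigma)$.

It suffices to find an $H$-stable parabolic subalgebra $\q\subset\g(\kappa)$ which contains $\tf$ and is such that $s$ acts trivially on its Levi quotient. Indeed, let $\Psi$ be the root system of this quotient. Then $\rho(H)\subset W(\Psi)$, and $x$ takes integer values on $\Psi$. A base of $\Psi$ extends to a base of $\Phi$, so there is $x'\in P^\vee$ which agrees with $x$ on $\Psi$. As $x-x'$ is fixed by $W(\Psi)$, we obtain $c_\sigma=x'-\sigma x'$, as required.

Let $\p$ and $\uf$ be the images in $\g(\kappa)$ of $\Lscr\cap\g(R)$ and $\tau\Lscr\cap\g(R)$. We have
\[
\Lscr=\Ad(k_2^{-1})\Bigl(\tf(R)\oplus\bigoplus_\alpha\tau^{-\langle\alpha,y\rangle}\g_\alpha(R)\Bigr).
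\]
So $\p$ is the parabolic subalgebra on which the cocharacter $\bar y=\bar k_2^{-1}y\bar k_2$ has weights $\geq0$, and $\uf$ is its nilradical. Both are stable under $H$ and $s$. Since $\gamma$ acts trivially on $\Lscr/\tau\Lscr$, the element $s$ acts trivially on $\p/\uf$. If $\tf\subset\p$ we are done, so from now on we assume $\tf\not\subset\p$.

\medskip\noindent\emph{Step 3: the tangent lattice.}
Put $\Theta=\Oscr\otimes_{\Oscr_v}\Der_L(\Oscr_v)$, where $\Oscr_v\subset K$ is the valuation ring. The elements $\partial\in\Theta$ extend to derivations of $\tilde K$. Set $\theta(\partial)=\tilde g^{-1}\partial\tilde g$, so that
\[
\theta(\partial)=\Ad(\tilde g^{-1})(\partial k_1\cdot k_1^{-1})+\frac{\partial\epsilon}{m\epsilon}\Ad(k_2^{-1})y+k_2^{-1}\partial k_2.
\]
If $\partial\epsilon\in\epsilon\Oscr$ then $\partial R\subset R$. For arbitrary $\partial$ we have $\epsilon\partial R\subset\tau R$. Therefore
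\begin{align}
\theta(\partial)&\in\Lscr+\g(R)&&\text{if }\partial\epsilon\in\epsilon\Oscr,\label{log}\\
\epsilon\,\theta(\partial)&\in\frac{\partial\epsilon}{m}\Ad(k_2^{-1})y+\tau\Lscr+\tau\g(R)&&\text{for all }\partial.\label{nonlog}
\end{align}
By the definition of $\uf$, if an element of $\Lscr+\g(R)$ has a pole, then its leading coefficient lies in $\uf$. Note also that $\tf\cap\uf=0$.

Let $\m=\bigoplus_\alpha\g_\alpha$ and let $\theta_\m$ be the component of $\theta$ in $\m$. We write $\ord$ for the order of vanishing on $\g(\tilde K)$, normalized by $\ord\epsilon=1$. We claim
\begin{equation}\label{claim}
\ord\theta_\m(\partial)>-1\quad\Longrightarrow\quad\partial\epsilon\in\epsilon\Oscr.
\end{equation}
Assume on the contrary that $\partial\epsilon$ is a unit, and put $b=\epsilon\theta(\partial)$. The $\m$-component of $b$ lies in $\tau\g(R)$. If $b$ had a pole, then by \eqref{nonlog} its leading coefficient would lie in $\tf\cap\uf$. So $b\in\g(R)$, and its reduction $\bar b$ lies in $\tf\cap(c\bar y+\uf)$ for some $c\in\kappa^*$. By \eqref{nonzero}, $\ad\bar b$ is invertible on $\g(\kappa)/\p$. Since $\tf$ centralizes $\bar b$, we get $\tf\subset\p$, which we have excluded. This proves \eqref{claim}.

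For $r\in\frac1m\ZZ$ let $\g_r\subset\g(\kappa)$ be the eigenspace of $s$ with eigenvalue $\zeta^{-mr}$, and put $\uf_r=\uf\cap\g_r$. As $\partial\xi=\Ad(\tilde g)[\theta(\partial),\mu]$, the map $\theta_\m$ identifies $\Theta$ with a full $\Oscr$-lattice $\Lambda$ in
\[
M=\bigoplus_\alpha\epsilon^{-\langle\alpha,x\rangle}\g_\alpha(\hat K).
\]
Let $M_{\ge r}$ and $M_{>r}$ be the lattices in $M$ defined by $\ord$. For $r\notin\ZZ$, taking the coefficient of $\epsilon^r$ identifies $M_{\ge r}/M_{>r}$ with $\g_r$. Let $\Lambda_r\subset\g_r$ be the image of $\Lambda\cap M_{\ge r}$. Then
\begin{equation}\label{inu}
\Lambda_r\subset\uf_r\qquad\text{for }-1<r<0.
\end{equation}
To see this, let $\ord\theta_\m(\partial)=r$. By \eqref{claim} and \eqref{log} the leading coefficient of $\theta(\partial)$ lies in $\uf$. In particular it does not lie in $\tf$, so it is the sum of the leading coefficient of $\theta_\m(\partial)$ and an element of $\tf$. Since $\uf$ is $s$-stable, we may project to $\g_r$.

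\medskip\noindent\emph{Step 4: self-duality.}
Up to sign, the form $\omega$ corresponds under $\theta_\m$ to
\[
\Omega:M\times M\to\hat K,\qquad\Omega(a,b)=(\mu,[a,b]).
\]
Because $v$ is symplectic, $\Lambda$ is self-dual for $\Omega$. The dual of $M_{\ge r}$ is $M_{>-1-r}$, as one checks on each pair of opposite root spaces. Hence the dual of $(\Lambda\cap M_{\ge r})+M_{>r}$ is
\[
(\Lambda+M_{>-1-r})\cap M_{\ge-1-r}=(\Lambda\cap M_{\ge-1-r})+M_{>-1-r}.
\]
So for $-1<r<0$ the subspaces $\Lambda_r\subset\g_r$ and $\Lambda_{-1-r}\subset\g_{-1-r}$ are each other's annihilators under $\Omega$. In particular their dimensions add up to $\dim\g_r$.

The Killing form also pairs $\g_r$ and $\g_{-1-r}$ perfectly, and it vanishes on $\uf\times\uf$. Thus $\dim\uf_r+\dim\uf_{-1-r}\le\dim\g_r$. It follows that \eqref{inu} is an equality, and hence
\begin{equation}\label{vanish}
(\mu,[\uf_r,\uf_{-1-r}])=0\qquad\text{for }-1<r<0.
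\end{equation}

\medskip\noindent\emph{Step 5: construction of $\q$.}
Put
\[
\mathfrak i=\sum_{-1<r<0}\bigl(\uf_r+[\uf_r,\uf_{-1-r}]\bigr).
\]
The $\uf_r$ which occur here are all the non-trivial eigenspaces of $s$ on $\p$. By the Jacobi identity $\mathfrak i$ is an ideal of $\p$, and it is $H$-stable.

Over $\bar\kappa$ choose a maximal torus containing $s$, and a Borel subgroup containing this torus whose Lie algebra $\mathfrak b$ lies in $\p$. Let $J$ be the set of simple roots, for these choices, which are trivial on $s$. Let $\n_J$ be the nilradical of the standard parabolic subalgebra whose Levi factor has base $J$. Then $\mathfrak i\subset\n_J$. Conversely $\mathfrak i$ contains the simple root spaces outside $J$, and these generate $\n_J$ as an ideal of $\mathfrak b$. So $\mathfrak i=\n_J$.

Consequently $\q=\mathfrak i^\perp$ is an $H$-stable parabolic subalgebra and $s$ acts trivially on $\q/\mathfrak i$. Since $\mu$ is fixed by $s$, equation \eqref{vanish} shows $\mu\in\q$. The kernel of $\ad\mu$ on $\mathfrak i$ is $\tf\cap\mathfrak i=0$. By duality $\ad\mu$ is invertible on $\g(\kappa)/\q$, and so $\tf\subset\q$. By Step 2 this finishes the proof.
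\end{proof}

\subsection{Lifting the root lattice}
Let $S$ be a finite $\Gamma$-stable set of symplectic divisors, none of which is a divisor on $X_L$. Let $\Pic(X_L,S)$ be the free abelian group on $S$ and the prime divisors of $X_L$, modulo the divisors of elements of $K^*$. Since $G$ is semisimple and simply connected, $X_L$ has only constant units and $\Pic X_L=P$ \cite{FI}. So there is an exact sequence
\begin{equation}\label{extension}
0\to\ZZ[S]\to\Pic(X_L,S)\to P\to0.
\end{equation}

\begin{proposition}\label{lifting}
The sequence \eqref{extension} is $\Gamma$-equivariant. If the hypotheses of Lemma \ref{key} hold for all $v\in S$, then $Q\to P$ lifts equivariantly to $\Pic(X_L,S)$.
\end{proposition}
\begin{proof}
View $g\in G(K)$ as a rational section of $\pi:G_L\to X_L$, $h\mapsto h\mu$. For $\varpi\in P$ the rational function $h\mapsto\varpi(g(\pi h)^{-1}h)$ has divisor $\pi^*E(\varpi)$ for a divisor $E(\varpi)$ on $X_L$. The homomorphism $E$ induces the isomorphism $P\cong\Pic X_L$.

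The semilinear automorphism $h\mapsto\sigma(h)n_\sigma^{-1}$ of $G_L$ covers $\sigma$, and by \eqref{cocycle} it sends the section $g$ to $gt_\sigma$. Therefore
\[
E(\sigma\varpi)=\sigma E(\varpi)+\operatorname{div}_{X_L}\bigl((\sigma\varpi)(t_\sigma)\bigr).
\]
This proves the first assertion. In $\Pic(X_L,S)$ it gives
\[
\sigma E(\varpi)-E(\sigma\varpi)=\sum_{v\in S}\langle\sigma\varpi,v(t_\sigma)\rangle\,v.
\]
Hence, under Shapiro's isomorphism
\[
\Ext^1_\Gamma(P,\ZZ[S])=\bigoplus_{v\in S/\Gamma}H^1(\Gamma_v,Q^\vee),
\]
the class of \eqref{extension} is $(c(v))_v$. Pulling back to $Q$ amounts to mapping $Q^\vee$ to $P^\vee$. By Lemma \ref{key} the pulled back extension splits.
\end{proof}

\begin{example}
The sequence \eqref{extension} itself need not split. For $\slf_2$, let $X$ be the quadric $h^2+4ef=\chi$ with $\chi$ a non-square, and let $L=F(\sqrt\chi)$. The functions $e$ and $h/2e$ are Darboux coordinates which identify $X$ birationally with $\mathbb A^2$. The line $e=0$ in $\mathbb A^2$ is a symplectic divisor $v$ along which $f$ has a simple pole. The group $\Pic(X_L,\{v\})$ is freely generated by the two lines $e=0$, $h=\pm\sqrt\chi$ on $X_L$, so it is $\ZZ[\Gamma]$. The root lattice lifts to the span of the difference of these lines, but the weight lattice does not lift.
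\end{example}

\section{Isomorphisms in the Poisson case}\label{poissonsection}
We keep the conventions of \S\ref{setting}, now for two groups $G$ and $G'$.

\begin{theorem}\label{poisson}
Let $X$, $X'$ be regular fibers over $F$ with full monodromy, and assume $F(X)\cong F(X')$ as Poisson $F$-algebras. In characteristic $p$ assume in addition that the coordinates of each of $X$, $X'$ have poles of order at most $C$ along the prime divisors of the other, and that $p$ exceeds a constant depending only on $\Phi$, $\Phi'$ and $C$. Then $\Phi^\natural\cong\Phi'^\natural$.
\end{theorem}
\begin{proof}
Let $L$ be generated over $F$ by the coordinates of $\mu$ and $\mu'$.Then $\Gamma\subset W\times W'$, and both projections are surjective. Identify $L(X)$ with $L(X')$.

Let $S$ be the set of prime divisors of $X'_L$ which, as valuations, are not prime divisors of $X_L$. Define $S'$ symmetrically. These are finite $\Gamma$-stable sets of symplectic divisors, and by definition
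\[
\Pic(X_L,S)=\Pic(X'_L,S').
\]
By Proposition \ref{lifting} this lattice satisfies the hypotheses of Proposition \ref{compare}.
\end{proof}

\begin{corollary}\label{poissoncor}
Let $\g$, $\g'$ be semisimple over $k$. If $\Frac S(\g)\cong\Frac S(\g')$ as Poisson $k$-algebras, then $\g^\natural\cong\g'^\natural$.
\end{corollary}
\begin{proof}
The Poisson center of $\Frac S(\g)$ is $F=k(\tf/W)$. Over it, $\Frac S(\g)$ is the function field of the generic fiber of $\g\to\tf/W$, which has full monodromy.
\end{proof}

\section{Reduction modulo $p$}
In this section $\g$ and $\g'$ are semisimple. We fix Chevalley bases, so that $\g_A$ makes sense for every commutative ring $A$. We put $\kk=\bar\FF_p$.

\subsection{Reminder on the center}\label{center}
Fix free generators $z_1,\dots,z_r$ of the center of $U(\g_\QQ)$ which lie in $U(\g_\ZZ)$ and whose symbols are basic invariants. The center of $D(\g)$ is $k(z_1,\dots,z_r)$ \cite[\S4.2]{Dix}. For $p$ large with respect to $\g$, the following facts hold for $\mathcal U=U(\g_\kk)$ \cite{Veld,MR}.
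\begin{enumerate}
\item The elements $\psi(a)=a^p-a^{[p]}$, with $a$ in the Chevalley basis, generate a central polynomial ring $Z_0\cong S(\g_\kk)$, over which $\mathcal U$ is a finite module.
\item We have $\mathcal U^G=\kk[z_1,\dots,z_r]\cong\kk[\tf^*]^W$. The symbols of the $z_i$ are basic invariants, and they form a regular sequence generating the prime ideal of the nilpotent cone $\mathcal N$.
\item The center of $\mathcal U$ is $Z_0\otimes_{Z_0^G}\mathcal U^G$. The map $Z_0^G\to\mathcal U^G$ is induced by the $W$-equivariant map $\tf^*\to\tf^*$ which is given by $\lambda\mapsto\lambda^p-\lambda$ on each coroot.
\end{enumerate}

Put $F=\kk(z_1,\dots,z_r)$. By (3) the center of $D(\g_\kk)$ is $F(X)$, where $X$ is the regular fiber through $\mu=\lambda^p-\lambda$ and $\lambda$ is the generic point of $\tf^*$. Since $\kk(\tf^*)/F$ has Galois group $W$, this fiber has full monodromy.

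Let $B$ be the fraction field of the Witt vectors of $\kk$. The minimum of the valuations of the PBW coefficients is a valuation $\nu$ on $U(\g_B)$, because $\mathcal U$ is a domain. It extends to $D(\g_B)$, with uniformizer $p$ and residue skew field $D(\g_\kk)$. The formula
\[
\{\bar a,\bar b\}=\overline{[a,b]/p}
\]
then defines a Poisson bracket on the center $F(X)$. It is $F$-bilinear, since the elements of $F$ have central lifts. By \cite{KR} we have
\begin{equation}\label{KR}
\{\psi(a),\psi(b)\}=-\psi([a,b])\qquad\text{for }a,b\in\g_{\FF_p},
\end{equation}
so that it is minus the Kirillov--Kostant bracket. We include a proof of \eqref{KR} in Appendix \ref{app}.

\subsection{Reducing an isomorphism}
\begin{proposition}\label{reduce}
Let $\phi:D(\g)\to D(\g')$ be a $k$-isomorphism. Then $\dim\g=\dim\g'$. Furthermore there is an integer $d$ such that, for infinitely many $p$, there exists a $\kk$-isomorphism $\bar\phi:D(\g_\kk)\to D(\g'_\kk)$ with the following properties.
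\begin{enumerate}
\item It maps $F$ onto $F'$ and preserves the Poisson brackets on the centers.
\item Both $\bar\phi$ and $\bar\phi^{-1}$ send the elements of the Chevalley basis to fractions $b^{-1}a$, where $a$, $b$ lie in the enveloping algebra and $b$ has PBW degree at most $d$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $(x_i)$, $(x'_j)$ be the Chevalley bases. Write
\[
\phi(x_i)=b'^{-1}a'_i,\qquad\phi^{-1}(x'_j)=b^{-1}a_j,
\]
and let $d$ bound the degrees of $b$ and $b'$. Write also $\phi(b)$ and $\phi^{-1}(b')$ as fractions. Finally write each $\phi(z_i)$ as a quotient of polynomials in the $z'_j$, and conversely.

The non-zero coefficients in all these expressions generate a finitely generated field $E\subset k$, and $\phi$ restricts to an isomorphism $D(\g_E)\cong D(\g'_E)$. By Cassels' embedding theorem \cite{Cas}, for infinitely many $p$ there is an embedding $E\to\QQ_p\subset B$ under which these finitely many coefficients become units. Since $D(\g_E)\otimes_EB$ is a localization of $U(\g_B)$, we obtain an isomorphism $\phi:D(\g_B)\to D(\g'_B)$.

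The $\phi(x_i)$ lie in the valuation ring of $\nu'$. So $\phi$ induces a homomorphism $\mathcal U\to D(\g'_\kk)$; let $I$ be its kernel. We have $x'_j=\phi(b)^{-1}\phi(a_j)$ and $\nu'(\phi(b))=0$. Hence $\mathcal U/I$ generates $D(\g'_\kk)$ as a skew field. Comparing transcendence degrees of centers, we find
\[
\dim\g'=\dim Z_0/(I\cap Z_0)\le\dim\g.
\]
By symmetry equality holds, so $I\cap Z_0=0$. As $\mathcal U$ is a domain which is finite over $Z_0$, this forces $I=0$.

It follows that $\nu'\circ\phi=\nu$. Therefore $\phi$ induces an isomorphism $\bar\phi$ of residue skew fields which respects the brackets. The remaining assertions follow by reducing the expressions chosen above.
\end{proof}

\subsection{Bounding the poles}
\begin{proposition}\label{bound}
Identify $F(X)$ and $F'(X')$ by means of $\bar\phi$. Then the coordinates of $X$ have poles of order at most $2d|W'|+2$ along every prime divisor $v$ of $X'$, and symmetrically.
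\end{proposition}
\begin{proof}
The central localization $A=\mathcal U'\otimes_{\mathcal U'^{G'}}F$ is a quotient of $U(\g'_F)$, and we give it the PBW filtration. By \S\ref{center}(2) its associated graded ring is the domain $F[\mathcal N']$. So $-\deg$ extends to a valuation on $D(\g'_\kk)$.

The center of $A$ is $F[X']$. When filtered by the degree in the coordinates $\psi(x'_j)$, it also has associated graded ring $F[\mathcal N']$. On symbols, the inclusion $F[X']\subset A$ is the relative Frobenius of $\mathcal N'$, which is injective. Hence an element of $F[X']$ which has degree $p\ell$ in $A$ is a polynomial of degree $\ell$ in the coordinates.

Let $n$ be the degree of $D(\g'_\kk)$ over its center and let $0\ne a\in A$. The reduced norm $\Nrd(a)$ lies in $F[X']$, since this ring is normal and $A$ is finite over it. By Wedderburn's factorization theorem $\Nrd(a)$ is a product of $n$ conjugates of $a$. Thus it has degree $n\deg a$ in $A$, and so it is a polynomial of degree $n\deg(a)/p$ in the coordinates. The variety $X'$ is a complete intersection of degree $|W'|$, the product of the degrees of the basic invariants. B\'ezout's theorem now gives
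\[
0\le v(\Nrd a)\le|W'|\,n\deg(a)/p.
\]

Let $e$ be a root vector in the Chevalley basis of $\g$, and write $e=b^{-1}a$ with $a,b\in A$ and $\deg b\le d$. As $\psi(e)=e^p$ is central, we have
\[
\psi(e)^n=\Nrd(e)^p=(\Nrd a/\Nrd b)^p.
\]
It follows that $v(\psi(e))\ge-d|W'|$. By \eqref{KR} the other coordinates of $X$ are, up to sign, brackets of two such elements. The bracket is regular on $X'$, so $v(\{f_1,f_2\})\ge v(f_1)+v(f_2)-2$. This gives the stated bound.
\end{proof}

\section{Isomorphisms of enveloping skew fields}
We can now prove the result announced in the introduction.

\begin{theorem}\label{main}
Let $\g$, $\g'$ be reductive over $k$. Then $D(\g)\cong D(\g')$ as $k$-algebras if and only if $\g$ and $\g'$ have the same dimension and the same rank, and $\g^\natural\cong\g'^\natural$.
\end{theorem}
\begin{proof}
For any two Lie algebras, $D(\mathfrak a)\otimes_kD(\mathfrak b)$ is a localization of $U(\mathfrak a\oplus\mathfrak b)$. So $D(\mathfrak a\oplus\mathfrak b)$ depends only on $D(\mathfrak a)$ and $D(\mathfrak b)$.

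Write $\g=\g^\natural\oplus\mathfrak a$. By \eqref{typeA} we have $D(\mathfrak a)\cong D_{n,s}$, where $s=\rk\mathfrak a$ and $2n+s=\dim\mathfrak a$. This shows that the conditions are sufficient.

Conversely assume $D(\g)\cong D(\g')$. We first reduce to the semisimple case. By \eqref{typeA},
\[
D(k\oplus\slf_3)\cong D_{3,3}\cong D(\slf_2^{\oplus3}).
\]
We may thus add the same large number of copies of $\slf_3$ to $\g$ and $\g'$, and then remove the centers by replacing summands $k\oplus\slf_3$ with $\slf_2^{\oplus3}$. This affects neither the hypothesis nor the conclusion.

So let $\g$ and $\g'$ be semisimple. Their ranks are the transcendence degrees of the centers of the skew fields, and hence are equal. Their dimensions are equal by Proposition \ref{reduce}. The same proposition provides, in arbitrarily large characteristic $p$, regular fibers $X$, $X'$ with full monodromy over a common field $F$, together with a Poisson $F$-isomorphism $F(X)\cong F(X')$. By Proposition \ref{bound} the pole orders are bounded independently of $p$. For $p$ large enough Theorem \ref{poisson} applies, and it gives $\g^\natural\cong\g'^\natural$.
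\end{proof}

Call two enveloping skew fields \emph{stably isomorphic} if they become isomorphic after tensoring each with a suitable Weyl skew field and taking fractions.

\begin{corollary}\label{stable}
Let $\g$, $\g'$ be reductive over $k$.
\begin{enumerate}
\item $D(\g)$ and $D(\g')$ are stably isomorphic if and only if $\g^\natural\cong\g'^\natural$.
\item If $\g$ and $\g'$ are simple and $D(\g)\cong D(\g')$, then $\g\cong\g'$.
\end{enumerate}
\end{corollary}
\begin{proof}
For $s\ge n$ we have $D_{n,s}\cong D(\slf_2^{\oplus n}\oplus k^{s-n})$. We can achieve $s\ge n$ on both sides by adjoining further central variables, so (1) follows from Theorem \ref{main}. For (2) it suffices to add that a simple Lie algebra of type $A$ is determined by its rank.
\end{proof}

\appendix
\section{Proof of the formula for the bracket on the $p$-center}\label{app}
We verify \eqref{KR}. Let $e$ be a root vector in the Chevalley basis, and let $z\in U(\g_\ZZ)$ be central modulo $p$. The binomial coefficients $\binom pi$, $0<i<p$, are divisible by $p$, and their alternating sum is zero because $p$ is odd. Therefore
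\[
(\ad e)^pz=\sum_{i=0}^p(-1)^i\binom pi e^{p-i}ze^i\equiv[e^p,z]\pmod{p^2}.
\]
By Wilson's theorem this gives $\{\psi(e),z\}=-e^{(p)}z$, where $e^{(p)}=(\ad e)^p/p!$. The operator $e^{(p)}$ is the coefficient of $t^p$ in the action of the root subgroup $x_e(t)$.

The map $\psi$ is $G$-equivariant and $p$-semilinear. So for $b\in\g_{\FF_p}$ we have
\[
x_e(t)\psi(b)=\psi(b)+t^p\psi([e,b])+\cdots.
\]
This proves \eqref{KR} for $a=e$. By the Jacobi identity, the elements $a$ for which \eqref{KR} holds for all $b$ form a Lie subalgebra. Since the root vectors generate $\g_{\FF_p}$, the formula holds in general.

\end{document}
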